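\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\Diff}{\mathrm{Diff}_{c}^{\infty}(M,\omega)}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\core}{\mathrm{core}}
\newcommand{\Z}{{\mathbb Z}}

\newtheorem{pro}{Proposition}[section]
\newtheorem{teo}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]

\begin{document}

\title[The von Neumann--Day problem for conservative diffeomorphisms]
{The von Neumann--Day problem for groups of conservative diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{MSC class. Primary: 37C85, 43A07; Secondary: 20F50, 57S05}
\maketitle

\section*{Abstract}
We study whether groups of $C^{\infty}$ diffeomorphisms preserving a volume or a
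symplectic form behave like linear groups with respect to amenability and torsion.
We show that every volume or symplectic manifold of dimension at least $2$ carries a
two-generator group of such diffeomorphisms that is non-amenable and contains no free
subgroup, and even no free subsemigroup, of rank $2$. If the volume is finite, the group
can be chosen to act as an infinite periodic group on a Cantor set whose complement has
arbitrarily small volume.

\section{Introduction}
By a theorem of Tits (1972) a finitely generated linear group is either virtually solvable
or contains a free subgroup of rank $2$ \cite{Tits}. In particular it is amenable if it has
no such subgroup. The von Neumann--Day problem asks whether the same holds in a given
class of groups. It fails for abstract groups, the first counterexamples being due to
Olshanskii \cite{Ol} and Adian \cite{Adian}.

Let $M$ be a smooth manifold without boundary, of dimension $d \geq 2$, and let $\omega$
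be a volume form or a symplectic form on $M$. We denote by $\vol$ the associated measure
and by $\Diff$ the group of compactly supported $C^{\infty}$ diffeomorphisms that preserve
$\omega$. Deciding which properties of linear groups pass to the finitely generated
subgroups of $\Diff$ is one of the themes surrounding the Zimmer program
(cf. \cite{Fisher}). We solve the von Neumann--Day problem for this class of groups.

A group is \emph{periodic} if all its elements have finite order. It is a \emph{$p$-group} if
these orders are powers of the prime $p$. Our result is the following.
\begin{main}
Suppose $\vol(M) < \infty$. Fix a prime $p$ and $\epsilon >0$. There exist a torsion-free
subgroup $H$ of $\Diff$, generated by two elements arbitrarily $C^{\infty}$-close to the
identity, and an $H$-invariant Cantor set $K$ with $\vol(M \setminus K) < \epsilon$, such that
\begin{enumerate}
\item for every $h \in H$ there is a power $n$ of $p$ such that $h^{n}$ is the identity in a
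neighborhood of $K$;
\item the normal subgroup $A = \{ h \in H : h_{|K} = Id \}$ is abelian;
\item the $p$-group $H/A$ induced on $K$ is non-amenable, and in particular infinite.
\end{enumerate}
\end{main}
The application to the von Neumann--Day problem needs no hypothesis on the volume.
\begin{cor}
\label{cor:day}
The group $\Diff$ contains a two-generator non-amenable subgroup in which any two elements
have commuting positive powers. This subgroup contains neither a free group nor a free
semigroup of rank $2$.
\end{cor}
\begin{proof}
Apply the Main Theorem to an open subset of finite volume and extend by the identity.
The group $H$ is non-amenable because its quotient $H/A$ is. Given $u,v \in H$ there is
$n \geq 1$ with $u^{n},v^{n} \in A$. Hence $u^{n}v^{n}=v^{n}u^{n}$, which is a non-trivial
relation between positive words.
\end{proof}

Let us compare with earlier work. Monod \cite{Monod} and Lodha and Moore \cite{LM}
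found non-amenable groups of piecewise projective homeomorphisms of the line without free
subgroups. Bonatti, Lodha and Triestino found obstructions to smoothing them \cite{BLT}.
Thompson's group $F$ has no free subgroup of rank $2$ \cite{BS} and acts smoothly on the
circle \cite{GS}, but that action preserves no volume form and the group contains free
subsemigroups. In fact Navas proved that a finitely generated group of $C^{1+\alpha}$
diffeomorphisms of the interval without free subsemigroups is virtually nilpotent
\cite{Navas}. In the real analytic category, Franks and Handel showed that a group of
area-preserving diffeomorphisms of the $2$-sphere with an infinite normal solvable subgroup
is virtually abelian \cite{FH}. The group $H$ shows that for $C^{\infty}$ area-preserving
diffeomorphisms of the sphere the hypotheses of these two theorems, even taken together, do
not imply amenability. We know of no earlier example of a non-amenable group of smooth
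volume-preserving diffeomorphisms of a compact manifold without free subgroups.

The Main Theorem is also related to the Burnside problem, which asks whether a finitely
generated periodic group of diffeomorphisms of a compact manifold is finite \cite{Fisher}.
The answer is positive if there is a finite orbit \cite[Guelman and Liousse]{GL}, and for
area-preserving groups of bounded exponent on the $2$-sphere
\cite[Hurtado, Kocsard and Rodr\'{\i}guez Hertz]{HKR}. It is also positive for groups of
smooth diffeomorphisms of a Cantor subset of the line \cite[Malicet and Militon]{MM}.
In dimension $2$ one can obtain infinite periodic groups on Cantor sets by placing in a
horseshoe a subshift whose topological full group contains the Grigorchuk group
\cite[Matte Bon]{MB}. Such a set has measure zero, and this gives no control on the group
generated by the ambient diffeomorphisms. In our examples the periodicity holds outside a
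set of arbitrarily small volume, and its failure is confined to an abelian normal subgroup.

\subsection{Towers and twists}
We describe the proof informally in the rest of the introduction. We obtain $H$ as the image
of a limit of actions of the free group $\Gamma$ of rank $2$. Each of these actions has an
invariant open set made of finitely many pieces. The pieces are permuted transitively, and
the stabilizer $P$ of a piece acts on it as the identity. Given a surjective homomorphism
$\chi: P \to \Z$ we modify the action so that $g \in P$ rotates some balls inside the piece
by the angle $2\pi\chi(g)/q$. The modification is $C^{\infty}$-small if $q$ is large, and
sectors of angle $2\pi/q$ provide the new pieces.

Nested rotations are a classical source of smooth odometers (cf. \cite{GST}), and Clark and
Hurder used them to embed solenoids in foliations \cite{CH}. The choice of $q$ after all the
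geometric data have been fixed is that of Anosov and Katok \cite{AK}.

\subsection{Creating torsion}
In order to make $w \in \Gamma$ periodic on the limit set, we pick a power $w^{n}$ acting
trivially on all the current pieces. From then on we use only homomorphisms that vanish on the
conjugates of $w^{n}$. If $w$ has large order in the current finite quotient, this removes only
a small proportion of the homomorphisms. The remaining ones force non-amenability.

This counting argument is due to Osin \cite{Osin} and Schlage-Puchta \cite{SP}, who
constructed abstract periodic groups of positive rank gradient; see also \cite{OO}.
A periodic group has no non-zero homomorphism to $\Z$, so their groups cannot be fed
directly into the geometric construction. We carry out the two constructions
simultaneously: the geometry dictates the exponents $n$, and the algebra dictates the
homomorphisms $\chi$.

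\subsection{Remarks}
We do not settle the Burnside problem for compact manifolds. The group $H$ has global
fixed points, so the subgroup $A$ cannot be removed by our method \cite{GL}. We also use
bump functions in an essential way. Hence we say nothing about Ghys's question on the
Tits alternative for real analytic diffeomorphisms (cf. \cite{Fisher}).

\section{Fundamental constructions}
From now on we suppose $\vol(M)<\infty$, and we fix a Riemannian metric on $M$ in order to
measure diameters. Let $\Gamma$ be the free group generated by $a$ and $b$.
Given a subgroup $P$ of $\Gamma$ we write $\core(P)=\cap_{g \in \Gamma}\, gPg^{-1}$.
The time one map of a vector field $X$ is denoted by $\exp(X)$.

\subsection{Local rotations}
\begin{defi}
A \emph{ball} is the image of a closed Euclidean ball $\{ |x| \leq r \}$ of ${\mathbb R}^{d}$ by
an embedding into $M$, defined in a neighborhood of it, that pulls $\omega$ back to the
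standard form. In the symplectic case the standard form is
$dx_{1} \wedge dx_{2} + \dots + dx_{d-1} \wedge dx_{d}$.
\end{defi}
The form $\omega$ is standard in suitable coordinates near every point. By Vitali's covering
theorem, every open subset of $M$ can be filled, up to a set of arbitrarily small volume, by
finitely many pairwise disjoint balls of arbitrarily small diameter.
\begin{lem}
\label{lem:rot}
Let $U \subset M$ be a non-empty open set and $\delta>0$. There exist a finite union
$B \subset U$ of pairwise disjoint balls of diameter less than $\delta$, and a vector field $X$
that preserves $\omega$ and is supported in $B$, with the following property. For every
integer $q \geq 2$ there is a non-empty open set $U' \subset B$ such that
\begin{itemize}
\item $\exp(X)$ is the identity on $U'$;
\item $\exp(\frac{l}{q}X)(U') \cap U' = \emptyset$ for every $l \in \Z \setminus q\Z$;
\item $q \, \vol(U') > \vol(U) - \delta$.
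\end{itemize}
\end{lem}
\begin{proof}
Choose a non-empty $B$ with $\vol(U \setminus B)<\delta/2$. In each ball $\{|x| \leq r\}$ of
$B$ choose an inner ball $\{|x|<r_{0}\}$, with $0<r_{0}<r$, so that the inner balls have total
volume greater than $\vol(U)-\delta$. Let $\beta$ be a smooth function equal to $1$ on
$[0,r_{0}^{2}]$ and to $0$ in a neighborhood of $[r^{2},\infty)$. If $\omega$ is a volume form
we define, in this ball,
\[ X = 2\pi \beta(|x|^{2}) \left( x_{1}\frac{\partial}{\partial x_{2}}
- x_{2}\frac{\partial}{\partial x_{1}} \right), \]
which has zero divergence. If $\omega$ is symplectic we let $X$ be the Hamiltonian vector field
of $\pm \pi \beta(|x|^{2})(x_{1}^{2}+x_{2}^{2})$. In both cases, with the appropriate sign,
$\exp(tX)$ acts on the inner ball as the rotation of angle $2\pi t$ in the variables
$(x_{1},x_{2})$. It suffices to take for $U'$ the union, over the balls of $B$, of the sectors
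\[ \{ |x|<r_{0}, \ (x_{1},x_{2}) \neq (0,0), \ 0<\arg(x_{1}+ix_{2})<2\pi/q \}. \qedhere \]
\end{proof}
\begin{rem}
The set $B$ and the vector field $X$ do not depend on $q$. This is what makes our
perturbations small in the $C^{\infty}$ topology.
\end{rem}

\subsection{Towers}
\begin{defi}
A \emph{tower} is a triple $(\rho,P,U)$, where $\rho: \Gamma \to \Diff$ is a homomorphism,
$P$ is a finite index subgroup of $\Gamma$ and $U$ is a non-empty relatively compact open
subset of $M$, such that
\[ \rho(g)_{|U}=Id \ \ \text{if} \ g \in P, \qquad
\rho(g)(U) \cap U = \emptyset \ \ \text{if} \ g \notin P . \]
The \emph{pieces} of the tower are the sets $U^{c}=\rho(g)(U)$, for $c=gP \in \Gamma/P$.
Their union $W$ is the \emph{body} of the tower.
\end{defi}
\begin{rem}
\label{rem:body}
The pieces are pairwise disjoint and $\rho(g)(U^{c})=U^{gc}$. Thus $W$ is invariant and
$\vol(W)=[\Gamma:P]\,\vol(U)$. If $g \in \core(P)$ then $\rho(g)$ is the identity on $W$.
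\end{rem}

\subsection{Twisting a tower}
Consider a tower $(\rho,P,U)$, a surjective homomorphism $\chi:P \to \Z$ and $\delta>0$.
Let $B$ and $X$ be given by Lemma \ref{lem:rot}. Choose a representative $r_{c}$ of each coset
$c \in \Gamma/P$, with $r_{P}=1$, and define
\[ \alpha(g,c)=r_{gc}^{-1}\, g\, r_{c} \in P, \qquad X^{c}=\rho(r_{c})_{*}X, \qquad
E=\bigcup_{c \in \Gamma/P} \rho(r_{c})(B) . \]
The set $E$ is a $\rho(\Gamma)$-invariant finite union of pairwise disjoint balls, each of them
contained in a piece. The vector fields $X^{c}$ have disjoint supports, so they commute.
Since $\rho(P)$ is trivial on $U$, we have $\rho(g)_{*}X^{c}=X^{gc}$.
For $g \in \Gamma$ and $t \in {\mathbb R}$ we set
\begin{equation}
\label{eq:twist}
Z(g)=\sum_{c \in \Gamma/P} \chi(\alpha(g,c))\, X^{c}, \qquad
\rho^{t}(g)=\rho(g) \circ \exp(tZ(g)).
\end{equation}
\begin{pro}
\label{pro:twist}
The map $\rho^{t}:\Gamma \to \Diff$ is a homomorphism for every $t \in {\mathbb R}$.
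Let $q \geq 2$, let $U'$ be the set given by Lemma \ref{lem:rot} and put $P'=\chi^{-1}(q\Z)$.
Then $(\rho^{1/q},P',U')$ is a tower, and its body $W'$ satisfies
\[ W' \subset E \subset W, \qquad \vol(W') > \vol(W)-[\Gamma:P]\,\delta . \]
\end{pro}
\begin{proof}
We have $\alpha(gh,c)=\alpha(g,hc)\alpha(h,c)$ and
\[ \rho(h)^{*}Z(g)=\sum_{c} \chi(\alpha(g,c))X^{h^{-1}c}=\sum_{c}\chi(\alpha(g,hc))X^{c}. \]
Therefore $Z(gh)=\rho(h)^{*}Z(g)+Z(h)$. These vector fields commute, so
\[ \rho^{t}(g) \circ \rho^{t}(h)
= \rho(gh) \circ \exp(t\rho(h)^{*}Z(g)) \circ \exp(tZ(h)) = \rho^{t}(gh). \]

The flow of $Z(g)$ preserves every piece. Hence $\rho^{1/q}(g)(U)$ is disjoint from $U$ if
$g \notin P$. If $g \in P$ then $\alpha(g,P)=g$, and $\rho^{1/q}(g)$ is equal to
$\exp(\frac{\chi(g)}{q}X)$ on $U$. This map is the identity on $U'$ if $g \in P'$, and it moves
$U'$ off itself otherwise. Thus $(\rho^{1/q},P',U')$ is a tower.

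The set $E$ contains $U'$ and is invariant by $\rho^{1/q}(\Gamma)$, so it contains $W'$.
Finally $[P:P']=q$ since $\chi$ is surjective. We obtain
$\vol(W')=[\Gamma:P]\,q\,\vol(U')>\vol(W)-[\Gamma:P]\,\delta$.
\end{proof}
\begin{defi}
We say that $(\rho^{1/q},P',U')$ is a \emph{twist} of $(\rho,P,U)$ by $\chi$ with
\emph{modulus} $q$.
\end{defi}
The next lemma singles out elements that are not affected by a twist.
\begin{lem}
\label{lem:still}
Let $g \in \core(P)$ be such that $\chi(r^{-1}gr)=0$ for every $r \in \Gamma$. Then
$g \in \core(P')$ and $\rho^{1/q}(g)=\rho(g)$.
\end{lem}
\begin{proof}
All the conjugates of $g$ belong to $\ker \chi \subset P'$. Moreover $gc=c$ for every coset $c$.
Hence $\alpha(g,c)=r_{c}^{-1}gr_{c}$ and $Z(g)=0$.
\end{proof}
\begin{lem}
\label{lem:pgroup}
If $q$ and $[\Gamma:\core(P)]$ are powers of $p$, then so is $[\Gamma:\core(P')]$.
\end{lem}
\begin{proof}
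The group $\core(P')$ is the kernel of the homomorphism
$\core(P) \to (\Z/q\Z)^{\Gamma/P}$ given by $g \mapsto (\chi(r_{c}^{-1}gr_{c}))_{c}$.
\end{proof}

\subsection{Classical results}
We denote by $d(G)$ the minimal number of generators of a group $G$. By Schreier's formula, a
subgroup of finite index $m$ in $\Gamma$ is free of rank $m+1$. We detect non-amenability
through the next result; the finitely presented case is due to Lackenby \cite{Lac}.
\begin{teo}[cf. \cite{AJN}]
\label{teo:rg}
Let $G$ be an infinite, finitely generated, amenable group. Let $G_{0}>G_{1}>\cdots$ be normal
subgroups of finite index in $G$ with trivial intersection. Then
$\lim_{k \to \infty} d(G_{k})/[G:G_{k}]=0$.
\end{teo}

\section{Homomorphisms vanishing on large powers}
This section contains the algebraic part of the construction. We fix an enumeration
$w_{1},w_{2},\ldots$ of $\Gamma \setminus \{1\}$.
\begin{defi}
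\label{def:sys}
A \emph{system} consists of a normal subgroup $N$ of finite index in $\Gamma$, a finite set $J$
of positive integers and integers $n_{j} \geq 1$ for $j \in J$. We require, for every
$j \in J$, that $w_{j}^{n_{j}} \in N$ and that the order of $w_{j}$ in $\Gamma/N$ is at least
$2^{j+1}$.

We denote by $R$ the normal closure in $\Gamma$ of $\{ w_{j}^{n_{j}} : j \in J \}$, and by $L$
the group of homomorphisms $N \to \Z$ that vanish on $R$.
\end{defi}
The group $L$ is free abelian of finite rank. It is invariant by conjugation: if $\lambda \in L$
and $r \in \Gamma$ then $g \mapsto \lambda(r^{-1}gr)$ belongs to $L$. The following estimate is
the count of \cite{Osin,SP}. It is important for us that it does not involve the exponents
$n_{j}$.
\begin{lem}
\label{lem:rank}
The rank of $L$ is greater than $[\Gamma:N]/2$.
\end{lem}
\begin{proof}
The group $\mathrm{Hom}(N,\Z)$ has rank $[\Gamma:N]+1$. Its subgroup $L$ is defined by the
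equations $\lambda(g w_{j}^{n_{j}} g^{-1})=0$, for $j \in J$ and $g \in \Gamma$. For fixed $j$
the equation depends only on the double coset $Ng\langle w_{j}\rangle$. The number of these
double cosets is $[\Gamma:N]$ divided by the order of $w_{j}$ in $\Gamma/N$. Hence $L$ is
defined by at most $[\Gamma:N]\sum_{j \geq 1}2^{-j-1}=[\Gamma:N]/2$ linear equations.
\end{proof}
\begin{defi}
Let $w \in \Gamma$ and let $e$ be its order in $\Gamma/N$. We say that $w$ is \emph{visible} in
the system if $\lambda(w^{e}) \neq 0$ for some $\lambda \in L$. Otherwise it is
\emph{invisible}.
\end{defi}
\begin{rem}
\label{rem:inv}
If $j \in J$ then $w_{j}$ is invisible, since $w_{j}^{n_{j}}$ is a positive power of
$w_{j}^{e}$ and belongs to $R$. If $w$ is invisible and $w^{n} \in N$, then
$\lambda(r^{-1}w^{n}r)=0$ for all $\lambda \in L$ and $r \in \Gamma$, by the invariance of $L$.
\end{rem}
\begin{lem}
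\label{lem:next}
Let $V$ be a finite set of indices $j$ such that $w_{j}$ is visible. For every sufficiently
large power $Q$ of $p$ the group
\[ N'=\{ g \in N : \lambda(g) \in Q\Z \ \ \forall \lambda \in L \} \]
is a normal subgroup of finite index in $\Gamma$ such that
\begin{itemize}
\item $d(N/N')>[\Gamma:N]/2$;
\item the order of $w_{j}$ in $\Gamma/N'$ is at least $2^{j+1}$ for every $j \in J \cup V$.
\end{itemize}
\end{lem}
\begin{proof}
The group $N'$ is normal because $L$ is invariant by conjugation. A basis
$\lambda_{1},\ldots,\lambda_{m}$ of $L$ identifies $\Z^{m}$ with the maximal torsion-free abelian
quotient of $N/R$. Thus $N/N' \cong (\Z/Q\Z)^{m}$, and the first item follows from Lemma
\ref{lem:rank}.

The second item holds for $j \in J$ since $N' \subset N$. Given $j \in V$ choose
$\lambda \in L$ with $\lambda(w_{j}^{e}) \neq 0$, where $e$ is the order of $w_{j}$ in
$\Gamma/N$. The order of $w_{j}$ in $\Gamma/N'$ is at least $Q/|\lambda(w_{j}^{e})|$.
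\end{proof}

\section{Construction of the action}
\label{sec:cons}
We can suppose $\epsilon<\vol(M)$. Let $D$ be a finite union of pairwise disjoint balls with
$\vol(M \setminus D)<\epsilon/2$. Let ${\mathcal D}$ be the group of elements of $\Diff$ that
are the identity outside $D$. The $C^{\infty}$ topology of ${\mathcal D}$ is defined by a
complete metric, which we denote by $\mathrm{dist}$. Fix $\eta>0$.

We construct a sequence of towers $(\rho_{i},P_{i},U_{i})_{i \geq 0}$, each of them a twist of
the previous one. We start with the trivial homomorphism $\rho_{0}$, the group $P_{0}=\Gamma$ and
the interior $U_{0}$ of $D$. A single twist is called a \emph{step}. The steps are grouped in
\emph{stages}, and each stage is governed by a system.

\subsection{One step}
\label{sec:step}
Suppose given the tower $(\rho_{i},P_{i},U_{i})$, with $\rho_{i}(\Gamma) \subset {\mathcal D}$
and body $W_{i} \subset D$. Suppose also given a surjective homomorphism
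$\chi_{i}:P_{i} \to \Z$ and a power $Q$ of $p$.

First we choose the number $\delta$ in Proposition \ref{pro:twist}. We require
$[\Gamma:P_{i}]\,\delta<2^{-i-2}\epsilon$, and that every ball of the resulting set $E=E_{i}$
have diameter less than $2^{-i}$. This is possible since the finitely many maps
$\rho_{i}(r_{c})$ are uniformly continuous. The vector fields $Z_{i}(g)$ of Equation
(\ref{eq:twist}) are now fixed.

Next we choose the modulus. We have $\rho_{i}^{t}(g) \to \rho_{i}(g)$ in ${\mathcal D}$ when
$t \to 0$. Hence there is a power $q_{i}$ of $p$, with $q_{i} \geq \max(Q,p)$, such that the twist
$(\rho_{i+1},P_{i+1},U_{i+1})$ by $\chi_{i}$ with modulus $q_{i}$ satisfies
\begin{equation}
\label{eq:small}
\mathrm{dist}(\rho_{i+1}(s),\rho_{i}(s))<2^{-i-1}\eta \qquad \text{for} \ s \in \{a,b\}.
\end{equation}
Proposition \ref{pro:twist} gives
\begin{equation}
\label{eq:nest}
W_{i+1} \subset E_{i} \subset W_{i}, \qquad
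\vol(W_{i} \setminus W_{i+1})<2^{-i-2}\epsilon .
\end{equation}
Notice that $\chi_{i}(P_{i+1}) \subset Q\Z$ and $\ker\chi_{i} \subset P_{i+1}$. All the indices
$[\Gamma:\core(P_{i})]$ are powers of $p$ by Lemma \ref{lem:pgroup}.

\subsection{One stage}
At the beginning of stage $k \geq 0$ we have a tower $(\rho_{i},P_{i},U_{i})$, with $i=i(k)$,
and a system $(N_{k},J_{k},(n_{j})_{j \in J_{k}})$. Let $R_{k}$ and $L_{k}$ be the associated
groups (cf. Definition \ref{def:sys}). The induction hypothesis is
\begin{equation}
\label{eq:ind}
R_{k} \subset P_{i(k)} \subset N_{k}.
\end{equation}
For $k=0$ we take $i(0)=0$, $N_{0}=\Gamma$ and $J_{0}=\emptyset$.

Let $V_{k}$ be the set of indices $j \leq k+1$ such that $w_{j}$ is visible in this system. It is
disjoint from $J_{k}$ by Remark \ref{rem:inv}. Lemma \ref{lem:next}, applied to $V_{k}$, provides
a power $Q_{k}$ of $p$ and a normal subgroup $N_{k+1} \subset N_{k}$ with
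\begin{equation}
\label{eq:rank}
d(N_{k}/N_{k+1})>[\Gamma:N_{k}]/2 .
\end{equation}

Let $\lambda_{1},\ldots,\lambda_{m}$ be a basis of $L_{k}$. We have $m \geq 1$ by Lemma
\ref{lem:rank}. We perform $m$ consecutive steps, one for each $\lambda_{l}$, as follows.
The current subgroup $P_{i}$ has finite index in $N_{k}$, so
$\lambda_{l}(P_{i})=e\Z$ for some $e \geq 1$. We apply the procedure of section
\ref{sec:step} with
\[ \chi_{i}=\frac{1}{e}\,(\lambda_{l})_{|P_{i}} \qquad \text{and} \qquad Q=Q_{k}. \]
The inclusion $R_{k} \subset P_{i}$ implies $R_{k} \subset P_{i+1}$, because $\lambda_{l}$
vanishes on $R_{k}$. We also have $\lambda_{l}(P_{i+1}) \subset Q_{k}\Z$. Thus, after the $m$
steps, the index $i(k+1)=i(k)+m$ satisfies
\[ R_{k} \subset P_{i(k+1)} \subset N_{k+1}. \]

The new exponents are chosen only now. We define
\[ J_{k+1}=J_{k} \cup V_{k}, \qquad n_{j}=[\Gamma:\core(P_{i(k+1)})] \ \ \text{for} \ j \in V_{k}, \]
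and we keep the exponents $n_{j}$ for $j \in J_{k}$. For $j \in V_{k}$ the element
$w_{j}^{n_{j}}$ belongs to the normal subgroup $\core(P_{i(k+1)})$. Together with Lemma
\ref{lem:next}, this shows that $(N_{k+1},J_{k+1},(n_{j}))$ is a system and that
(\ref{eq:ind}) holds for $k+1$. The induction is complete.

\subsection{The limit}
The sequences $\rho_{i}(a)$ and $\rho_{i}(b)$ converge in ${\mathcal D}$ by (\ref{eq:small}).
Their limits define a homomorphism $\rho:\Gamma \to {\mathcal D}$ with
$\rho(g)=\lim \rho_{i}(g)$ for every $g \in \Gamma$. We define
\[ H=\rho(\Gamma), \qquad K_{0}=\bigcap_{i \geq 0} W_{i}=\bigcap_{i \geq 0} E_{i}, \]
and we let $K$ be the support of the restriction of $\vol$ to the compact set $K_{0}$.
The generators $\rho(a)$ and $\rho(b)$ are at distance less than $\eta$ from the identity.
\begin{lem}
\label{lem:limit}
Let $i \geq 0$ and $g \in \Gamma$. Then $\rho(g)=\rho_{i}(g)$ outside $E_{i}$, and
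$\rho(g)(U_{i}^{c})=U_{i}^{gc}$ for every $c \in \Gamma/P_{i}$. In particular $W_{i}$ is
$H$-invariant.
\end{lem}
\begin{proof}
For $l>i$ the map $\rho_{i}(g)^{-1} \circ \rho_{l}(g)$ is a composition of flows of vector
fields supported in $E_{i}$, by (\ref{eq:twist}) and (\ref{eq:nest}). Thus it is the identity
outside $E_{i}$ and it preserves every ball of $E_{i}$. Both properties pass to the limit
$\rho_{i}(g)^{-1} \circ \rho(g)$. Since each of these balls is contained in a piece, the limit
preserves every piece.
\end{proof}
\begin{pro}
\label{pro:cantor}
The set $K$ is an $H$-invariant Cantor set and $\vol(M \setminus K)<\epsilon$.
\end{pro}
\begin{proof}
The set $K_{0}$ is invariant by Lemma \ref{lem:limit}. It is totally disconnected, since $E_{i}$
is a finite disjoint union of compact sets of diameter less than $2^{-i}$. By (\ref{eq:nest}),
\[ \vol(M \setminus K_{0})<\frac{\epsilon}{2}+\sum_{i \geq 0}2^{-i-2}\epsilon=\epsilon . \]
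The closed subset $K$ of $K_{0}$ has the same volume as $K_{0}$, so it is non-empty. It is
invariant because $H$ preserves $\vol$. It has no isolated points because $\vol$ has no atoms.
\end{proof}

\section{Algebraic structure of the group}
In this section we complete the proof of the Main Theorem. We denote
$C=\cap_{i \geq 0}\,\core(P_{i})$.

\subsection{Periodicity near $K$}
\begin{pro}
\label{pro:per}
For every $w \in \Gamma$ there is a power $n$ of $p$ such that $\rho(w^{n})$ is the identity in a
neighborhood of $K$.
\end{pro}
\begin{proof}
We can suppose $w=w_{j}$ for some $j$. We claim that there is $k_{0}$ such that $w$ is invisible
at every stage $k \geq k_{0}$. If $w$ is invisible at every stage $k \geq j$ there is nothing to
prove. If it is visible at some stage $k \geq j$, then $j \in V_{k} \subset J_{l}$ for all $l>k$,
and the claim follows from Remark \ref{rem:inv}.

Put $i_{0}=i(k_{0})$, $n=[\Gamma:\core(P_{i_{0}})]$ and $g=w^{n}$. Let us show by induction that
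\[ g \in \core(P_{i}) \quad \text{and} \quad \rho_{i}(g)=\rho_{i_{0}}(g)
\qquad \text{for all} \ i \geq i_{0}. \]
This is clear for $i=i_{0}$. Suppose that it holds for $i$, and let $k \geq k_{0}$ be the stage
containing the step from $i$ to $i+1$. Then $g \in N_{k}$, and $\chi_{i}$ is a rational multiple
of the restriction of an element of $L_{k}$. Remark \ref{rem:inv} implies that $\chi_{i}$
vanishes on all the conjugates of $g$. The statement for $i+1$ follows from Lemma
\ref{lem:still}.

We obtain $\rho(g)=\rho_{i_{0}}(g)$. By Remark \ref{rem:body} this map is the identity on the open
set $W_{i_{0}}$, which contains $K$.
\end{proof}

\subsection{The kernel of the restriction to $K$}
\begin{pro}
\label{pro:ker}
We have $\rho(g)_{|K}=Id$ if and only if $g \in C$. In particular $A=\rho(C)$ and
$H/A \cong \Gamma/C$. Moreover $A$ is abelian.
\end{pro}
\begin{proof}
If $g \in C$ then $\rho_{i}(g)$ is the identity on $W_{i} \supset K_{0}$ for every $i$. Hence
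$\rho(g)$ is the identity on $K_{0}$.

Suppose $g \notin C$. There are $i \geq 0$ and $c \in \Gamma/P_{i}$ with $gc \neq c$. The group
$H$ permutes the pieces of the $i$-th tower transitively, and $K$ is a non-empty invariant subset
of their union. Thus $K$ meets $U_{i}^{c}$. Since $\rho(g)$ sends $U_{i}^{c}$ to a different
piece, it is not the identity on $K$.

It remains to show that $\rho(g)$ and $\rho(h)$ commute for $g,h \in C$. The manifold $M$ is the
disjoint union of the $H$-invariant sets
\[ M \setminus W_{0}, \qquad K_{0}, \qquad W_{i} \setminus W_{i+1} \ \ (i \geq 0). \]
Both maps are the identity on the first two sets. On $W_{i} \setminus W_{i+1}$ we have
\[ \rho(g)=\rho_{i+1}(g)=\rho_{i}(g) \circ \exp(Z_{i}(g)/q_{i})=\exp(Z_{i}(g)/q_{i}). \]
The first equality follows from Lemma \ref{lem:limit} and $E_{i+1} \subset W_{i+1}$. The last one
holds because the flow of $Z_{i}(g)$ preserves $W_{i}$, where $\rho_{i}(g)$ is the identity. The
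same formula holds for $h$. The vector fields $Z_{i}(g)$ and $Z_{i}(h)$ commute, since they are
linear combinations with constant coefficients of the commuting vector fields $X^{c}$ of that
step. Hence $\rho(g)$ and $\rho(h)$ commute on $W_{i} \setminus W_{i+1}$.
\end{proof}

\subsection{Non-amenability}
\begin{pro}
\label{pro:nonam}
The group $\Gamma/C$ is non-amenable.
\end{pro}
\begin{proof}
Let $N_{\infty}=\cap_{k \geq 0}N_{k}$. We have $C \subset N_{\infty}$ by (\ref{eq:ind}), so
$G=\Gamma/N_{\infty}$ is a quotient of $\Gamma/C$. The subgroups $G_{k}=N_{k}/N_{\infty}$ are
normal, have finite index in $G$ and have trivial intersection. Equation (\ref{eq:rank}) gives
\[ d(G_{k}) \geq d(G_{k}/G_{k+1})=d(N_{k}/N_{k+1})>[G:G_{k}]/2 . \]
In particular the sequence $(G_{k})$ is strictly decreasing and $G$ is infinite. By Theorem
\ref{teo:rg} the group $G$ is non-amenable, and then so is $\Gamma/C$.
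\end{proof}

\begin{proof}[Proof of the Main Theorem]
Consider the group $H$ and the set $K$ of section \ref{sec:cons}. The two generators are as close
to the identity as we wish, since $\eta$ is arbitrary. Proposition \ref{pro:cantor} gives the
properties of $K$. Items (1), (2) and (3) follow from Propositions \ref{pro:per}, \ref{pro:ker}
and \ref{pro:nonam}.

Finally let $h \in H$ be of finite order. By averaging, $h$ is an isometry of some Riemannian
metric. It is the identity on the open set $M \setminus D$, which meets every connected component
of $M$. Hence $h=Id$, and $H$ is torsion-free.
\end{proof}
\begin{rem}
The group $A$ is infinite, since $H$ is torsion-free and non-trivial while $H/A$ is periodic.
Thus $H$ does have an infinite normal solvable subgroup, as in the theorem of Franks and Handel
quoted in the introduction.
\end{rem}

\end{document}
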